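\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
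\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\frakS}{\mathfrak{S}}

\title[]{Existence of Foliations and Symplectic Foliations of Small Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a manifold of dimension $m$, every distribution of rank at most $m/4$ is homotopic to an involutive one. This is the integrability statement predicted by the Haefliger--Thurston conjecture, in half of the predicted range. It follows that on an open manifold every regular bivector field of rank at most $m/4$ is homotopic to a regular Poisson structure, so that in these ranks the existence of a symplectic foliation depends on the tangent bundle alone. The main step is to show that the normal bundle map $B\Gamma_q\to BO(q)$ has a section over the skeleton of dimension $\lfloor 4q/3\rfloor$.
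\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A symplectic foliation is a foliation whose leaves carry smoothly varying symplectic forms or, what amounts to the same, a Poisson structure of constant rank. Geudens, Tortorella and Zambon \cite{GTZ} describe all the symplectic foliations close to a given one. We are concerned with the question that comes first, and which they single out in their introduction: when does a symplectic foliation exist?

On open manifolds, Fernandes and Frejlich \cite{FF} reduced this question to another one. They proved that a regular bivector field $\Pi$ can be deformed into a regular Poisson structure exactly when the distribution $\im\Pi^\sharp$ can be deformed into an involutive one. By Bott's vanishing theorem \cite{Bott}, this condition can fail. Deciding when it holds is a central problem of foliation theory, and we solve that problem for all distributions whose rank is at most a quarter of the dimension.

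\bigskip
\paragraph{\bf Integrability up to homotopy}
Let $D$ be a distribution of rank $k$ and corank $q$ on a manifold $M$ of dimension $m=k+q$. By the work of Haefliger \cite{Hae} and Thurston \cite{Th1}, it is homotopic to an involutive distribution if and only if the classifying map of $TM/D$ lifts along a certain fibration
\[
F_q\longrightarrow B\Gamma_q\overset{\nu}{\longrightarrow} BO(q).
\]
Haefliger showed that $F_q$ is $q$-connected, and Thurston \cite{Th2} that it is $(q+1)$-connected. Hence the lift exists when $k\le 2$. Bott's obstructions appear only when $m\ge 2q+2$. The Haefliger--Thurston conjecture says that $F_q$ is $2q$-connected, which would give a lift whenever $k\le (m+1)/2$. We construct lifts without determining any new homotopy group of $F_q$ (see Thm.~\ref{thm:main}, Cor.~\ref{cor:fol} and Cor.~\ref{cor:poisson}).

\bigskip
\noindent
\textbf{Main Theorem.} \emph{Every real vector bundle of rank $q$ over a CW complex of dimension at most $4q/3$ is the normal bundle of a $\Gamma_q$-structure. Consequently, for any manifold $M$ of dimension $m$:
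\begin{enumerate}
\item every distribution of rank at most $m/4$ is homotopic to an involutive distribution;
\item if $M$ is open, every regular bivector field of rank at most $m/4$ is homotopic, through regular bivector fields, to a regular Poisson structure.
\end{enumerate}}

\bigskip
Statement (1) includes closed manifolds and imposes no condition on the normal bundle. We do not reach the conjectured bound $(m+1)/2$, and we make no claim about Poisson structures on closed manifolds.

\bigskip
\paragraph{\bf A rational obstruction}
In our range of dimensions, the lifting problem has a single obstruction $\gamma$, which lies in a twisted cohomology group of $BO(q)$. Nothing useful is known about the coefficients. In particular they could contain divisible torsion, so it would not be enough to prove that a multiple of $\gamma$ vanishes.

We use instead the fact that bundles with discrete structure group always lift. Comparing the normalizer of a maximal torus with a discrete torsion subgroup, we show that $\gamma$ is the image of a class $\bar\gamma$ in a \emph{rational} cohomology theory (see Prop.~\ref{prop:bargamma}). The class $\bar\gamma$ vanishes on any space carrying a lift that is suitably compatible with this torsion subgroup (see Lemma~\ref{lem:criterion}).

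\bigskip
\paragraph{\bf Two constructions of Haefliger structures}
The rational cohomology of $BSO(q)$ is generated by the Pontryagin classes and, for even $q$, the Euler class. Accordingly we need two kinds of lifts.
\begin{itemize}
\item[i)] A convex combination of flat connections on a circle bundle is flat along the level sets of the coefficients. We use transverse coordinates as coefficients, including the radial coordinates of the line bundles themselves. Each such coordinate accounts for \emph{two} dimensions of the base (see Prop.~\ref{prop:twist}). This settles the case of odd $q$.
\item[ii)] A bundle with non-zero Euler class has no trivial summand to supply coordinates. Here we let the holonomy act affinely on some transverse planes, and rotate the remaining planes by the automorphy factor of a theta function (see \S\ref{subsec:group}). This settles the case of even $q$.
\end{itemize}

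\bigskip
\paragraph{\bf Relation to the literature.}
Besides distributions of rank two, Thurston \cite{Th1} treated those with trivial normal bundle and those of rank at most $m/2$ on the sphere $S^m$. Nariman \cite{Nar} studied the Haefliger--Thurston conjecture for bundles over bases of low dimension, where a few more cases can be reached. We know of no earlier result that covers all distributions of a given rank $k\ge4$ once the dimension is large, or all regular bivector fields of a given rank at least four on open manifolds of large dimension.

Several of our tools are classical. The single obstruction class is due to Larmore \cite{Lar}, and we use it in the form given by Klein and Williams \cite{KW}. Finite subgroups were used to study $B\Gamma_q$ by Bott and Heitsch \cite{BH}. Their combination with the transfer of Becker and Gottlieb \cite{BG} appears in Milnor's work on Lie groups made discrete \cite{Mil2} and, for $B\Gamma_q$, in \cite{Nar}. Our way of separating rational from torsion information is modelled on Sullivan's arithmetic square. The open cover in \S\ref{subsec:twist} is the one behind the usual upper bound for the \v{S}varc genus \cite{Sv}, and the flat plane bundles in \S\ref{sec:euler} come from Milnor \cite{Mil1}.

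\bigskip
\paragraph{\bf Structure of the paper.}
Section~\ref{sec:setup} introduces Haefliger structures and the obstruction class $\gamma$.

In Section~\ref{sec:rational} we construct the rational class $\bar\gamma$ and give a criterion for its vanishing.

Section~\ref{sec:pontryagin} contains the first construction, and Section~\ref{sec:euler} the second.

In Section~\ref{sec:main} we prove the Main Theorem and draw consequences for foliations and symplectic foliations.

Appendix~\ref{app:twisted} lists the facts about twisted cohomology that we use. Appendix~\ref{app:flat} proves a lemma on flat bundles.

\section{\textsf{Distributions and Haefliger Structures}}\label{sec:setup}

We first quote the theorems that turn the existence of foliations into a lifting problem. Then we attach an obstruction class to that problem.

\subsection{Basic definitions}
Manifolds, foliations and diffeomorphisms are of class $C^\infty$. Manifolds have no boundary, and a manifold is \emph{open} if it has no compact component. All other spaces have the homotopy type of CW complexes. We write $\Gamma_q$ for the groupoid of germs of local diffeomorphisms of $\bbR^q$, with the sheaf topology.

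\begin{definition}
A \emph{$\Gamma_q$-structure} on a space $X$ is given by an open cover $\{V_\alpha\}$, continuous maps $f_\alpha\colon V_\alpha\to\bbR^q$, and a continuous cocycle $g_{\alpha\beta}\colon V_\alpha\cap V_\beta\to\Gamma_q$ such that the germ $g_{\alpha\beta}(x)$ has source $f_\beta(x)$ and target $f_\alpha(x)$. The derivatives of the $g_{\alpha\beta}$ define its \emph{normal bundle}.

A \emph{Haefliger structure on a vector bundle} $\xi\to X$ of rank $q$ is a $\Gamma_q$-structure on $X$ together with an isomorphism between its normal bundle and $\xi$. Two of them are \emph{concordant} if they are the two ends of a Haefliger structure on the pullback of $\xi$ to $X\times[0,1]$.
\end{definition}

Haefliger structures can be pulled back and added, and both operations respect concordance. All the ones that we construct arise as follows.

\begin{example}\label{ex:charts}
Let $W\to X$ be a bundle with fibre $\bbR^q$ and smooth transition maps, and let $s$ be a section. Suppose we are given an open cover $\{V_\alpha\}$ and maps $\kappa_\alpha\colon W|_{V_\alpha}\to\bbR^q$ that restrict to diffeomorphisms on the fibres, continuously in the $C^\infty$ topology. Suppose also that near each point of $s(V_\alpha\cap V_\beta)$ we have $\kappa_\alpha=g\circ\kappa_\beta$ for some diffeomorphism $g$ of $\bbR^q$. The maps $\kappa_\alpha\circ s$ and the germs of the $g$ then define a Haefliger structure on the vertical tangent bundle of $W$ along $s$. If $W$ is a vector bundle, this is a Haefliger structure on $W$.

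In particular, this applies to a bundle associated with an action of a discrete group on $\bbR^q$. When the action is linear and $s=0$, we call the result the \emph{flat} Haefliger structure.
\end{example}

\begin{theorem}[Haefliger \cite{Hae}]\label{thm:hae}
There is a fibration $\nu\colon B\Gamma_q\to BO(q)$ such that concordance classes of Haefliger structures on $\xi\to X$ correspond naturally to vertical homotopy classes of lifts of the classifying map of $\xi$. Its fibre $F_q$ is $q$-connected.
\end{theorem}

\begin{theorem}[Thurston \cite{Th1}]\label{thm:thu}
Let $D$ be a distribution of corank at least two on a manifold $M$. If $TM/D$ admits a Haefliger structure, then $D$ is homotopic to an involutive distribution.
\end{theorem}

\begin{theorem}[Fernandes--Frejlich \cite{FF}]\label{thm:ff}
Let $\Pi$ be a regular bivector field on an open manifold. If $\im\Pi^\sharp$ is homotopic to an involutive distribution, then $\Pi$ is homotopic through regular bivector fields to a regular Poisson structure.
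\end{theorem}

\subsection{The obstruction class}
Until the end of \S\ref{sec:euler} we work in the following set-up.

\bigskip
\begin{mdframed}
\begin{itemize}
\item $k$ and $q$ are positive integers with $q\ge 3k$. We put $m=q+k$ and $r=\lfloor q/2\rfloor$.
\item $B=BO(q)$. A space over $B$ carries the pullback of the universal bundle.
\item $T^b=(\bbR/\bbZ)^b$ acts on $\bbC^b$ by rotating the coordinates. We write $\bfe\colon\bbR^b\to T^b$ for the projection.
\item $\mu=\bbQ/\bbZ$, with the discrete topology.
\item $T=T^r\subset O(q)$ is the standard maximal torus, and $N$ is its normalizer.
\end{itemize}
\end{mdframed}
\bigskip

Any map $A\to X$ is regarded as a pair $(X,A)$ by means of its mapping cylinder. We refer to Appendix~\ref{app:twisted} for parametrized spectra and for the properties (A1)--(A4) of their cohomology.

Let $\calS$ be the constant parametrized sphere spectrum over $B$, and let $\widetilde\calC$ be the fibrewise cofibre of the map $\Sigma^\infty_B(B\Gamma_q)_+\to\calS$. Its fibre is the suspension spectrum of the unreduced suspension of $F_q$. Let $\calC$ be the fibrewise Postnikov truncation of $\widetilde\calC$ that kills all homotopy groups above degree $m$. By Theorem~\ref{thm:hae}, the homotopy groups of the fibre of $\calC$ vanish outside the degrees $q+2,\dots,m$. For a pair over $B$ we set
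\[
h^j(X,A):=H^j(X,A;\calC).
\]
The map $\calS\to\calC$ has a canonical null-homotopy after pullback to $B\Gamma_q$, so it defines a class in $h^0(B,B\Gamma_q)$.

\begin{definition}
Let $(X,A)$ be a pair over $B$ with a Haefliger structure over $A$. Its \emph{obstruction class} $\gamma(X,A)\in h^0(X,A)$ is the pullback of the class above along $(X,A)\to(B,B\Gamma_q)$. We write $\gamma:=\gamma(B,\emptyset)$.
\end{definition}

The obstruction class is natural, and it depends on the structure over $A$ only up to concordance.

\begin{lemma}\label{lem:obs}
\begin{enumerate}
\item Let $(X,A)$ be a CW pair, and let $X'$ be the union of $A$ with the cells of dimension at most $m$. If the Haefliger structure over $A$ extends over $X'$, then $\gamma(X,A)=0$.
\item If $\gamma=0$, then every vector bundle of rank $q$ over a CW complex of dimension at most $m$ admits a Haefliger structure.
\end{enumerate}
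\end{lemma}

\begin{proof}
(1) The class $\gamma(X,A)$ is the image of $\gamma(X,X')$, and $h^0(X,X')=0$ by (A1).

(2) Let $\dim X\le m$. The fibre of $\widetilde\calC\to\calC$ has no homotopy in degrees $\le m$, so $H^0(X;\widetilde\calC)\to h^0(X)$ is injective. Thus the untruncated obstruction class vanishes on $X$. Since $F_q$ is $q$-connected and $m\le 2q+1$, Theorem~\ref{thm:KW} provides a lift.
\end{proof}

\section{\textsf{Making the Obstruction Rational}}\label{sec:rational}

In this section we lift $\gamma$ to a cohomology theory with values in $\bbQ$-vector spaces. We then explain how explicit Haefliger structures force the lifted class to vanish.

\subsection{Divisible pairs}
Let $\bar\calC:=F(H\bbQ,\calC)$ be the fibrewise function spectrum, and put $\bar h^j(X,A):=H^j(X,A;\bar\calC)$. The unit of $H\bbQ$ induces a natural map $\bar h^*\to h^*$. Since $H\bbQ$ is the rational sphere spectrum, the homotopy groups $\pi_t$ and $\bar\pi_t$ of the fibres of $\calC$ and $\bar\calC$ fit in exact sequences
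\[
0\longrightarrow\Ext(\bbQ,\pi_{t+1})\longrightarrow\bar\pi_t\longrightarrow\Hom(\bbQ,\pi_t)\longrightarrow0 .
\]
So the $\bar\pi_t$ are $\bbQ$-vector spaces, and they vanish unless $q+1\le t\le m$.

For a space $X$ over $B$, let $\hat X$ be the double cover pulled back from $BSO(q)$.

\begin{definition}
A pair $(X,A)$ over $B$ is \emph{divisible} if $H_*(\hat X,\hat A;\bbZ/p)=0$ for every prime $p$.
\end{definition}

For pairs over $BSO(q)$, the double covers can be ignored both here and in the next lemma.

\begin{lemma}\label{lem:div}
Let $(X,A)$ be a pair over $B$.
\begin{enumerate}
\item If $H_i(\hat X,\hat A;\bbQ)=0$ for $i\le m+j$, then $\bar h^j(X,A)=0$.
\item If $(X,A)$ is divisible, then $\bar h^*(X,A)\to h^*(X,A)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The local systems $\pi_t$ and $\bar\pi_t$ come from $\pi_1(B)=\bbZ/2$. Hence (1) follows from (A1).

For (2), the cellular chains of $(\hat X,\hat A)$ form a bounded below complex of free $\bbZ[\bbZ/2]$-modules. Multiplication by any prime is a quasi-isomorphism of this complex, hence a chain homotopy equivalence. So the groups $H^*(X,A;\pi_t)$ are uniquely divisible. By induction over the finite Postnikov tower of $\calC$, the same holds for $h^*(X,A)$. In other words, the spectrum $Z$ of sections of $\calC$ over $(X,A)$ has rational homotopy groups. Therefore $F(H\bbQ,Z)\to Z$ is an equivalence, and its source is the spectrum of sections of $\bar\calC$.
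\end{proof}

From now on we regard the obstruction class of a divisible pair as an element of $\bar h^0$.

\begin{example}\label{ex:div}
We have $N=T\rtimes W$, where $W$ is the finite group generated by the permutations of the coordinate planes and the reflections in the coordinate hyperplanes. Let $N_\mu:=\mu^r\rtimes W$, a discrete group. The homotopy fibre of $BN_\mu\to BN$ is a $K(\bbQ^r,1)$, which has the mod $p$ homology of a point. So $(BN,BN_\mu)$ is divisible. The same argument applies to $(BT^b,B\mu^b)$ for $b\le r$. We equip $BN_\mu$ and $B\mu^b$ with their flat Haefliger structures.
\end{example}

\subsection{The rational obstruction class}

\begin{proposition}\label{prop:bargamma}
There is a class $\bar\gamma\in\bar h^0(B)$ with the following properties.
\begin{enumerate}
\item Its image in $h^0(B)$ is $\gamma$.
\item Its pullback to $BT$ is the image of $\gamma(BT,B\mu^r)$ in $\bar h^0(BT)$.
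\end{enumerate}
\end{proposition}

\begin{proof}
The fibre $O(q)/N$ of $BN\to B$ is the quotient of $SO(q)/T$ by the Weyl group of $SO(q)$. It is rationally acyclic and has Euler characteristic one. By Lemma~\ref{lem:div}(1), the map $\bar h^0(B)\to\bar h^0(BN)$ is an isomorphism. Let $\bar\gamma$ be the class corresponding to the image of $\gamma(BN,BN_\mu)$ in $\bar h^0(BN)$. Then (2) holds by naturality.

The image of $\bar\gamma$ in $h^0(B)$ has the same pullback to $BN$ as $\gamma$. By (A2), the map $h^0(B)\to h^0(BN)$ is injective. This proves (1).
\end{proof}

Our goal is now to prove that $\bar\gamma=0$. The next lemma is the link with geometry.

\begin{lemma}\label{lem:criterion}
Let $B\mu^r\to G\to BT$ be a factorization of the natural map such that $(BT,G)$ is divisible. Fix a Haefliger structure over $G$ that restricts to the flat one over $B\mu^r$. Let $(Y,Y_0)\to(BT,G)$ be a map of pairs, where $(Y,Y_0)$ is a divisible CW pair.

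Assume that the induced structure over $Y_0$ extends, up to concordance, over the cells of $Y$ of dimension at most $m$. Then the pullback of $\bar\gamma$ to $Y$ is zero.
\end{lemma}

\begin{proof}
The class $\gamma(BT,G)\in\bar h^0(BT,G)$ restricts to $\gamma(BT,B\mu^r)$. By Proposition~\ref{prop:bargamma}(2), its image in $\bar h^0(BT)$ is the pullback of $\bar\gamma$. Hence the pullback of $\bar\gamma$ to $Y$ is the image of $\gamma(Y,Y_0)\in\bar h^0(Y,Y_0)=h^0(Y,Y_0)$. This class vanishes by Lemma~\ref{lem:obs}(1).
\end{proof}

\section{\textsf{Twisting Sums of Line Bundles}}\label{sec:pontryagin}

This section gives the first construction of Haefliger structures. We deduce from it that $\bar\gamma$ vanishes on the part of $B$ that is described by Pontryagin classes.

\subsection{The twisting construction}\label{subsec:twist}
A \emph{flat structure} on a principal $T^b$-bundle is a reduction to the discrete group underlying $T^b$. It singles out the \emph{flat} local sections, any two of which differ by a locally constant map to $T^b$.

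\begin{proposition}\label{prop:twist}
Let $1\le b\le a$ be integers, and let $(X,A)$ be a simplicial pair whose simplices outside $A$ have dimension at most $2a+1$. Let $Q\to X$ be a principal $T^b$-bundle with a flat structure over $A$, and put $L=Q\times_{T^b}\bbC^b$. Then the flat Haefliger structure on $(L\oplus\bbR^{a-b})|_A$ extends over $X$.
\end{proposition}

\begin{proof}
\emph{Step 1: a cover by $a+1$ open sets.}
The flat structure extends over all vertices and edges, so we may assume that $A$ contains the $1$-skeleton. Sort the vertices of the barycentric subdivision of $X$ into classes $0,\dots,a$. Class $0$ consists of the barycentres of the simplices of $A$. For $l\ge1$, class $l$ consists of the barycentres of the other simplices of dimension $2l$ or $2l+1$. Let $t_l\colon X\to[0,1]$ be the sum of the barycentric coordinates of the vertices of class $l$. Then $t_0+\dots+t_a=1$, and $t_0=1$ on $A$.

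The open set $U_l=\{t_l>0\}$ deformation retracts onto the full subcomplex spanned by class $l$. For $l=0$ this subcomplex is $A$, so the flat structure extends over $U_0$. For $l\ge1$ it is a graph, so $Q$ has a section $\sigma_l$ over $U_l$. We give $Q|_{U_l}$ the flat structure for which $\sigma_l$ is flat.

\smallskip
\emph{Step 2: turning the $t_l$ into transverse coordinates.}
On $\bbC^b\times\bbR^{a-b}$, with coordinates $z_1,\dots,z_b$ and $y_{b+1},\dots,y_a$, define
\[
\tau_l=|z_l|^2\quad(1\le l\le b),\qquad \tau_l=y_l\quad(b<l\le a),\qquad \tau_0=1-\tau_1-\dots-\tau_a .
\]
These smooth functions are $T^b$-invariant, so they are defined on the total space of $L\oplus\bbR^{a-b}$. Let $s$ be the following section of this bundle. For $l\le b$, its $l$-th component is $\sqrt{t_l}$ times the unit section of the $l$-th line bundle determined by $\sigma_l$, extended by zero outside $U_l$. For $l>b$, its $l$-th component is $t_l$. Then $\tau_l\circ s=t_l$ for all $l$, and $s=0$ on $A$.

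Put $\varepsilon=1/(2a+2)$. Choose a smooth function $\chi$ that vanishes on $(-\infty,\varepsilon]$ and is positive elsewhere, and set
\[
\phi_l=\frac{\chi(\tau_l)}{\chi(\tau_0)+\dots+\chi(\tau_a)} .
\]
The denominator is positive, because at each point some $\tau_l$ is at least $1/(a+1)$. The $\phi_l$ form a $T^b$-invariant smooth partition of unity on $\bbC^b\times\bbR^{a-b}$, and $\phi_l$ vanishes where $\tau_l\le\varepsilon$.

\smallskip
\emph{Step 3: the charts.}
Given $x_0\in X$, let $I=\{l:t_l(x_0)>0\}$. Choose a contractible neighbourhood $V$ of $x_0$ that lies in $U_l$ for $l\in I$, and on which $t_l<\varepsilon$ for $l\notin I$. Choose a section $\sigma$ of $Q|_V$. For $l\in I$, choose a continuous map $\theta_l\colon V\to\bbR^b$ such that $\sigma\cdot\bfe(\theta_l)$ is flat for the $l$-th flat structure. Define
\begin{equation}\label{eq:chart}
\kappa\big([\sigma(x),z],y\big)=\Big(\bfe\Big(-\sum_{l\in I}\phi_l(z,y)\,\theta_l(x)\Big)\,z,\ y\Big).
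\end{equation}
Since the $\phi_l$ are $T^b$-invariant, $\kappa$ is a diffeomorphism on each fibre; its inverse is obtained by changing the sign.

Let $\kappa'$ be a second chart, built from $V',I',\sigma',\theta_l'$, and let $x\in V\cap V'$. Near $s(x)$ the functions $\phi_l$ with $l\notin I\cap I'$ vanish, so the remaining ones add up to $1$. Near $x$ write $\sigma'=\sigma\cdot\bfe(\theta)$, so that the fibre coordinates are related by $z'=\bfe(-\theta)z$. For $l\in I\cap I'$ we have $\theta_l'=\theta_l-\theta+c_l$ with $c_l\in\bbR^b$ constant, because two flat sections differ by a locally constant element of $T^b$. Substituting in \eqref{eq:chart}, the terms in $\theta$ cancel, and near $s(x)$ we obtain
\[
\kappa'=g\circ\kappa,\qquad\text{where}\quad g(z,y)=\Big(\bfe\Big(-\sum_{l\in I\cap I'}\phi_l(z,y)\,c_l\Big)\,z,\ y\Big).
\]
The diffeomorphism $g$ does not depend on the point of the base. So Example~\ref{ex:charts} gives a Haefliger structure on $L\oplus\bbR^{a-b}$.

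Over $A$ we have $s=0$, and $\phi_0=1$ near the zero section. There the charts are the flat linear trivializations, as required.
\end{proof}

\begin{example}
The bundle $\mathcal O(1)\oplus\bbR^{a-1}$ over $\bbC P^a$ admits a Haefliger structure. Its rank is $a+1$, while the base has dimension $2a$. For large $a$ this is far outside the range given by the known connectivity of $F_{a+1}$.
\end{example}

\subsection{Vanishing in odd rank}

\begin{proposition}\label{prop:odd}
Let $q'$ be the largest odd integer with $q'\le q$. Then the pullback of $\bar\gamma$ to $BSO(q')$ is zero. In particular, $\bar\gamma=0$ if $q$ is odd.
\end{proposition}

\begin{proof}
Put $a=\lfloor m/2\rfloor$ and $b=\lfloor m/4\rfloor$. Since $q\ge 3m/4$ and $m\ge4$, we have
\[
1\le b\le a,\qquad m\le 2a+1,\qquad a+b\le q,\qquad 2b+1\le q'.
\]
Over $BT^b$ the universal bundle is $L\oplus\bbR^{q-2b}$, and $q-2b\ge a-b$. Represent $(BT^b,B\mu^b)$ by a simplicial pair. By Proposition~\ref{prop:twist}, the flat Haefliger structure over $B\mu^b$ extends over all simplices of dimension at most $m$. Lemma~\ref{lem:criterion}, with $G=B\mu^r$, shows that $\bar\gamma$ vanishes on $BT^b$.

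The fibre of $BT^b\to BSO(2b+1)$ has non-zero Euler characteristic. By (A2), $\bar\gamma$ vanishes on $BSO(2b+1)$. The rational homology of the pair $(BSO(q'),BSO(2b+1))$ vanishes in degrees at most $4b+3$, and $m\le4b+3$. By Lemma~\ref{lem:div}(1), $\bar\gamma$ vanishes on $BSO(q')$.

The last statement follows from (A2), applied to the double cover $BSO(q)\to B$.
\end{proof}

\section{\textsf{Affine Holonomy and the Euler Class}}\label{sec:euler}

In this section $q=2r$ is even. In \S\ref{subsec:beta} we write $\bar\gamma$ as the product of the Euler class with a class $\beta$ that only involves low degrees. In \S\ref{subsec:group} we construct a space $P$ on which $\bar\gamma$ vanishes. In \S\ref{subsec:detect} we show that $P$ is large enough to detect $\beta$.

\subsection{Dividing by the Euler class}\label{subsec:beta}
Let $\calP=\prod_{j\ge1}K(\bbQ,4j)$. The rational Pontryagin classes define maps $BSO(j)\to\calP$ for all $j$.

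\begin{lemma}\label{lem:beta}
The restriction of $\bar\calC$ to $BSO(q)$ is the pullback of a parametrized spectrum over $\calP$, whose cohomology we again denote by $\bar h^*$. There is a class $\beta\in\bar h^{-q}(\calP)$ such that
\[
\bar\gamma=e\cdot\beta\qquad\text{in }\bar h^0(BSO(q)),
\]
where $e$ is the rational Euler class.
\end{lemma}

\begin{proof}
The rational homology of the pair $(\calP,BSO(q))$ vanishes in degrees at most $q$, and $k+1\le q$. The fibre $\bar C$ of $\bar\calC$ has rational homotopy groups, concentrated in the degrees $q+1,\dots,q+k$. So the universal cover of $B\Aut(\bar C)$ has rational homotopy groups, which vanish above degree $k$ (see (A4)). By obstruction theory, the classifying map $BSO(q)\to B\Aut(\bar C)$ extends over $\calP$. This proves the first statement. Note that Lemma~\ref{lem:div}(1) holds for pairs over $\calP$, with the same proof.

By Proposition~\ref{prop:odd}, $\bar\gamma$ vanishes on the sphere bundle $BSO(q-1)\to BSO(q)$. The Gysin sequence (A3) shows that $\bar\gamma$ is the product of $e$ with a class in $\bar h^{-q}(BSO(q))$. That class extends to $\calP$, because $\bar h^{1-q}(\calP,BSO(q))=0$ by Lemma~\ref{lem:div}(1).
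\end{proof}

\subsection{A group of diffeomorphisms}\label{subsec:group}
Put
\[
b=\lfloor k/4\rfloor,\qquad n=r-b,\qquad\text{so that}\quad\bbR^q=(\bbR^2)^n\times\bbC^b .
\]
The case $b=0$ is allowed. By Lemma~\ref{lem:rational}, there are a closed oriented surface $\Sigma$ of positive genus, with fundamental group $\pi$, and a homomorphism $\rho\colon\pi\to SL_2(\bbQ)$ whose associated plane bundle $\eta\to\Sigma$ has non-zero Euler class.

Let $\calJ_n$ be the group of all diffeomorphisms of $\bbR^q$ of the form
\begin{equation}\label{eq:J}
(w_1,\dots,w_n,z)\longmapsto\Big(g_1w_1+v_1,\ \dots,\ g_nw_n+v_n,\ \bfe\big(\ell_1(w_1)+\dots+\ell_n(w_n)+c\big)\,z\Big),
\end{equation}
where $g_l\in SL_2(\bbQ)$, $v_l\in\bbQ^2$, $\ell_l\in\Hom(\bbQ^2,\bbQ^b)$ and $c\in\bbQ^b$. Forgetting $c$ gives a central extension
\begin{equation}\label{eq:ext}
1\longrightarrow\mu^b\longrightarrow\calJ_n\longrightarrow\calK^n\longrightarrow1,\qquad
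\calK=\big(\bbQ^2\oplus\Hom(\bbQ^2,\bbQ^b)\big)\rtimes SL_2(\bbQ).
\end{equation}
Let $e_1,\dots,e_b$ be the standard basis of $\bbQ^b$. The subgroups
\[
V_i=\big\{\big(v,\ \det(v,\cdot)\,e_i\big):v\in\bbQ^2\big\}\subset\calK,\qquad i=1,\dots,b,
\]
are isomorphic to $\bbQ^2$ and are normalized by $SL_2(\bbQ)$. We let $\pi\times\{\pm1\}$ act on them by $\pm\rho$, and form the groups
\[
\Lambda=(V_1*\dots*V_b)\rtimes\pi\qquad\text{and}\qquad\Lambda^+=(V_1*\dots*V_b)\rtimes(\pi\times\{\pm1\}).
\]
There are natural homomorphisms $\pi\subset\Lambda\subset\Lambda^+\to\calK$.

\begin{definition}
We denote by $P_0\to P\to P^+$ the classifying spaces of the pullbacks of the extension \eqref{eq:ext} to $\pi^n\subset\Lambda^n\subset(\Lambda^+)^n$.
\end{definition}

The map $P\to P^+$ is a finite covering, and $P_0=\Sigma^n\times B\mu^b$. All three spaces project to $\Sigma^n$.

The action \eqref{eq:J} defines a flat bundle with fibre $\bbR^q$ over $P^+$. Choose a section with values in the subbundle $\{z=0\}$, and vanishing over $P_0$. This is possible because that subbundle has contractible fibres. Along $\{z=0\}$, the derivative of \eqref{eq:J} is the direct sum of the $g_l$ and of an element of $T^b$. So the vertical tangent bundle along our section contains complex line bundles $L_1,\dots,L_b$, defined over $P^+$. By Example~\ref{ex:charts} we obtain, over $P$, a Haefliger structure on
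\begin{equation}\label{eq:xi}
\xi=\eta_1\oplus\dots\oplus\eta_n\oplus L_1\oplus\dots\oplus L_b ,
\end{equation}
where $\eta_l$ is the pullback of $\eta$ from the $l$-th factor of $\Sigma^n$. Over $P_0$ it is the sum of the flat structures on the summands. The splitting \eqref{eq:xi} gives a map $P\to BT$, and we regard $P$ as a space over $B$ through it.

To apply Lemma~\ref{lem:criterion} we need a space $G$ that receives $P_0$.

\begin{lemma}\label{lem:G1}
There is a factorization $B\mu\to G_1\to BT^1$ with the following properties.
\begin{enumerate}
\item Both maps are isomorphisms in mod $p$ homology, for every prime $p$.
\item The flat Haefliger structure of rank two over $B\mu$ extends over $G_1$.
\item Every map $\Sigma\to BT^1$ lifts to $G_1$ up to homotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_1$ be the mapping cone of $K(\bbQ,1)\to B\mu$. The composite $K(\bbQ,1)\to BT^1$ factors through the contractible space $B\bbR$, so $B\mu\to BT^1$ extends over $G_1$. Since $K(\bbQ,1)$ is acyclic mod $p$, (1) follows from Example~\ref{ex:div}.

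We can take for $K(\bbQ,1)$ a two-dimensional mapping telescope. Then $(G_1,B\mu)$ can be represented by a simplicial pair of relative dimension three, and (2) is the case $a=b=1$ of Proposition~\ref{prop:twist}.

The space $G_1$ is simply connected. As $H_2(B\mu;\bbZ)=0$, we have $H_2(G_1;\bbZ)=\ker(\bbQ\to\mu)=\bbZ$. By (1), the map from this group to $H_2(BT^1;\bbZ)=\bbZ$ is an isomorphism modulo every prime, hence an isomorphism. So $G_1\to BT^1$ is an isomorphism on $\pi_1$ and $\pi_2$, which gives (3).
\end{proof}

\begin{proposition}\label{prop:P}
The pullback of $\bar\gamma$ to $P$ is zero.
\end{proposition}

\begin{proof}
The group $V_1*\dots*V_b$ is acyclic mod $p$. Hence $\pi^n\to\Lambda^n$ is an isomorphism in mod $p$ homology. Comparing the spectral sequences of the two central extensions by $\mu^b$, we see that $(P,P_0)$ is divisible.

Let $G=G_1^n\times B\mu^b$. Equip it with the sum of the structures from Lemma~\ref{lem:G1}(2) and the flat structure over $B\mu^b$. The pair $(BT,G)$ is divisible by Lemma~\ref{lem:G1}(1). Lifting the classifying map of $\eta$ to $G_1$, we obtain a map of pairs $(P,P_0)\to(BT,G)$.

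The bundle $\eta$ now has two Haefliger structures: the flat one, and the one pulled back from $G_1$. They are concordant, because $\dim\Sigma=2$ and $F_2$ is $2$-connected. Taking sums, the structure induced on $P_0$ by $G$ is concordant to the sum of the flat structures. The latter extends over $P$ by construction. So Lemma~\ref{lem:criterion} applies.
\end{proof}

\subsection{Detecting the class $\beta$}\label{subsec:detect}
Let $R$ be the wedge of $b$ rational $2$-spheres, and let $u_1,\dots,u_b$ be the corresponding basis of $H^2(R;\bbQ)$. Write $x_i\in H^2(P^+;\bbQ)$ for the first Chern class of $L_i$.

\begin{lemma}\label{lem:model}
There is a map $P^+\to\Sigma^n\times R^n$, whose first component is the natural projection, which is an isomorphism in rational homology and pulls back $\sum_{l=1}^n\pr_l^*u_i$ to $x_i$.
\end{lemma}

\begin{proof}
Torsion abelian groups are rationally acyclic, so $P^+\to(B\Lambda^+)^n$ is an isomorphism in rational homology. The product of $n$ copies of the extension of $\Lambda^+$ maps onto the extension of $(\Lambda^+)^n$ with torsion abelian kernel. Under this map $L_i$ pulls back to the tensor product of $n$ copies of the corresponding bundle for $n=1$. So it suffices to treat the case $n=1$, where we may regard $x_i$ as a class on $B\Lambda^+$.

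The space $B\Lambda^+$ is the union of the spaces $K_i=B\big(V_i\rtimes(\pi\times\{\pm1\})\big)$, glued along $K_0=B(\pi\times\{\pm1\})$. For $j\ne i$, including $j=0$, the class $x_i$ vanishes on $K_j$, because there $L_i$ is flat with holonomy in $\mu$. Thus $x_i$ comes from a class in $H^2(K_i,K_0;\bbQ)$, which we also call $x_i$.

This class is non-zero on $BV_i$. Indeed, over the lattice $\bbZ^2\subset V_i$, the bundle $L_i$ is the line bundle on $\bbR^2/\bbZ^2$ with automorphy factor $e^{2\pi\sqrt{-1}\det(v,w)}$, and this bundle has degree $\pm2$.

Now $H^*(V_i;\bbQ)=\wedge^*(\bbQ^2)^*$. The element $-1$ acts by $-1$ on the part of degree one, and $\pi\times\{\pm1\}$ acts trivially on the part of degree two. By the Hochschild--Serre spectral sequence,
\[
H^*(K_i,K_0;\bbQ)\cong H^{*-2}\big(\Sigma;\wedge^2(\bbQ^2)^*\big)
\]
is the free $H^*(\Sigma;\bbQ)$-module generated by $x_i$. The automorphism of $(K_i,K_0)$ that multiplies $V_i$ by $2$ acts on this module as multiplication by $4$. It multiplies $x_i^2$ by $16$, so $x_i^2=0$.

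The rational $2$-sphere $S^2_\bbQ$ is the homotopy fibre of the cup square $K(\bbQ,2)\to K(\bbQ,4)$. Hence $x_i$ is induced by a based map $K_i/K_0\to S^2_\bbQ$. Together these maps give $B\Lambda^+\to R$. By the computation above, $B\Lambda^+\to\Sigma\times R$ is an isomorphism in rational homology.
\end{proof}

\begin{proposition}\label{prop:even}
If $q$ is even, then $\bar\gamma=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:beta} and (A2), it suffices to prove that $\beta=0$.

Let $\calA=K(\bbQ^b,2)$, with tautological classes $x_1,\dots,x_b$, and let $\calA\to\calP$ be the map defined by the total class $\prod_i(1+x_i^2)$. Any space $Y$ with $b$ chosen classes $x_i\in H^2(Y;\bbQ)$ maps to $\calA$, hence to $\calP$. We consider the class
\[
\delta:=x_1\cdots x_b\cdot\beta\in\bar h^{-2n}(\calA)
\]
and its pullbacks to such spaces. Whether a pullback of $\delta$, or its product with an ordinary cohomology class, vanishes depends only on the homotopy class of the map to $\calA$.

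\smallskip
\emph{Step 1: $\delta$ vanishes on $R^n$.}
The bundle $\xi$ in \eqref{eq:xi} has total Pontryagin class $\prod_i(1+x_i^2)$, since $e(\eta)^2=0$. Its Euler class is $\epsilon\cdot x_1\cdots x_b$, where $\epsilon=e(\eta)\times\dots\times e(\eta)$ is a non-zero class on $\Sigma^n$. By Proposition~\ref{prop:P} and Lemma~\ref{lem:beta}, we have $\epsilon\cdot\delta=0$ on $P$.

As $P\to P^+$ is a finite covering, $\epsilon\cdot\delta=0$ on $P^+$ by (A2). Equip $R^n$ with the classes $x_i=\sum_l\pr_l^*u_i$. By Lemmas~\ref{lem:model} and~\ref{lem:div}(1), $\epsilon\cdot\delta=0$ on $\Sigma^n\times R^n$. The Leray--Hirsch theorem (A3) for the projection to $R^n$ now gives $\delta=0$ on $R^n$.

\smallskip
\emph{Step 2: $\delta$ vanishes on $\calA$.}
Let $Y$ be the homotopy quotient of $R^n$ by the symmetric group $\frakS_n$. The classes $x_i$ are invariant, so they descend to $Y$, and $\delta=0$ on $Y$ by (A2).

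The ring $H^*(Y;\bbQ)=H^*(R^n;\bbQ)^{\frakS_n}$ has a basis consisting of the symmetrizations of the tensors $u_{i_1}\otimes\dots\otimes u_{i_j}\otimes1\otimes\dots\otimes1$, where $i_1\le\dots\le i_j$ and $j\le n$. These are non-zero multiples of the monomials $x_{i_1}\cdots x_{i_j}$. Therefore the rational homology of $(\calA,Y)$ vanishes in degrees at most $2n+1$. Since $k+4b\le2k\le q$, we have
\[
m-2n=k+2b\le q-2b=2n .
\]
By Lemma~\ref{lem:div}(1), $\bar h^{-2n}(\calA,Y)=0$. Hence $\delta=0$ on $\calA$.

\smallskip
\emph{Step 3: $\beta=0$.}
By Step 2, $x_1\cdots x_b\cdot\beta=0$ on $BT^b$, and the map $BT^b\to\calP$ factors through $BSO(2b+1)$. The rational cohomology of $BT^b$ maps onto that of the fibre $SO(2b+1)/T^b$. The class $x_1\cdots x_b$ is non-zero on this fibre, because it divides the product of the positive roots, which is the Euler class of the fibre. So it is part of a Leray--Hirsch basis, and (A3) gives $\beta=0$ on $BSO(2b+1)$.

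Finally, the rational homology of $(\calP,BSO(2b+1))$ vanishes in degrees at most $4b+3$, and $m-q=k\le4b+3$. By Lemma~\ref{lem:div}(1), $\beta=0$.
\end{proof}

\section{\textsf{Existence of Foliations and Symplectic Foliations}}\label{sec:main}

We now assemble the results of the previous sections and translate them back into geometry.

\subsection{Haefliger structures and foliations}

\begin{theorem}{\bf (Main theorem)}\label{thm:main}
Let $X$ be a CW complex of dimension $d$, and let $\xi\to X$ be a real vector bundle of rank $q$. If $3d\le4q$, then $\xi$ admits a Haefliger structure. Equivalently, $\nu\colon B\Gamma_q\to BO(q)$ has a section over the skeleton of dimension $\lfloor4q/3\rfloor$.
\end{theorem}

\begin{proof}
If $d\le q$, this follows from Theorem~\ref{thm:hae}. Otherwise put $k=d-q$. Then $q\ge3k$, so we are in the set-up of \S\ref{sec:setup} with $m=d$. By Propositions~\ref{prop:odd} and~\ref{prop:even} we have $\bar\gamma=0$. Hence $\gamma=0$ by Proposition~\ref{prop:bargamma}(1), and Lemma~\ref{lem:obs}(2) concludes the proof.
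\end{proof}

\begin{corollary}\label{cor:fol}
On a manifold of dimension $m$, every distribution of rank $k\le m/4$ is homotopic to an involutive distribution. In particular, a manifold with $k\le m/4$ everywhere independent vector fields has a $k$-dimensional foliation with trivial tangent bundle.
\end{corollary}

\begin{proof}
We may assume that $k\ge1$. The normal bundle has rank $q=m-k\ge3m/4\ge3$, and the manifold can be triangulated. Apply Theorems~\ref{thm:main} and~\ref{thm:thu}.
\end{proof}

\begin{corollary}
For $j\le4q/3$, the map $\nu_*\colon H_j(B\Gamma_q;\bbZ)\to H_j(BO(q);\bbZ)$ is surjective. The same holds for the orientation double covers. Hence, in these degrees, the Pontryagin and Euler classes of transversely oriented $\Gamma_q$-structures satisfy no rational relations beyond those that hold for all oriented vector bundles of rank $q$.
\end{corollary}

\begin{proof}
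The homology of a skeleton maps onto the homology of the whole space, in all degrees up to the dimension of the skeleton.
\end{proof}

\subsection{Symplectic foliations}

\begin{corollary}\label{cor:poisson}
Let $\Pi$ be a regular bivector field of rank at most $m/4$ on a manifold $M$ of dimension $m$.
\begin{enumerate}
\item $\Pi$ is homotopic, through regular bivector fields, to one whose image is involutive.
\item If $M$ is open, $\Pi$ is homotopic, through regular bivector fields, to a regular Poisson structure.
\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:fol}, there is a homotopy $D_t$ from $D_0=\im\Pi^\sharp$ to an involutive distribution. Choose a family of bundle isomorphisms $D_0\to D_t$ starting at the identity, and use it to transport $\Pi\in\Gamma(\wedge^2D_0)$. This proves (1). Statement (2) follows from Theorem~\ref{thm:ff}.
\end{proof}

\begin{corollary}
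Let $M$ be an open manifold of dimension $m$, and let $2n\le m/4$. Then $M$ admits a symplectic foliation of rank $2n$ if and only if $TM$ has a subbundle of rank $2n$ that admits a complex structure.
\end{corollary}

\begin{proof}
A real vector bundle admits a complex structure exactly when it admits a non-degenerate $2$-form. So such a subbundle exists exactly when $M$ has a regular bivector field of rank $2n$. Apply Corollary~\ref{cor:poisson}(2).
\end{proof}

\begin{example}[Some bound on the rank is needed]
We recall Bott's example \cite{Bott}. The holomorphic contact distribution on $\bbC P^5$ is a complex subbundle of real rank $8$, with quotient $\mathcal O(2)$. It is therefore the image of a regular bivector field on the open manifold $\bbC P^5\times\bbR$. The normal bundle has rank $q=3$, and $p_1^2\neq0$ in degree $8>2q$. By Bott's vanishing theorem, this bivector field is not homotopic to a regular Poisson structure.
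\end{example}

\begin{remark}
The constant $1/4$ comes from Proposition~\ref{prop:odd}. There we need about $m/4$ planes to carry the Pontryagin classes, and about $m/2$ transverse parameters, of which the planes supply one each. This adds up to $3m/4$ transverse dimensions. The angular coordinates of the planes are never used as parameters, and they account exactly for the gap between our range and the conjectured one.
\end{remark}

\appendix

\section{Twisted Cohomology}\label{app:twisted}

We collect the standard facts on parametrized spectra that were used above; see \cite{MS,ABG}.

Let $\calE$ be a parametrized spectrum over a connected space $B$, and let $\pi_t$ be the local systems formed by the homotopy groups of its fibres. For a pair $(X,A)$ over $B$, the group $H^j(X,A;\calE)$ is the homotopy group of degree $-j$ of the spectrum of sections of $\calE$ over $X$ that are trivialized over $A$. These groups form a cohomology theory on pairs over $B$. We call $\calE$ \emph{rational} if all the $\pi_t$ are $\bbQ$-vector spaces.

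\begin{itemize}
\item[(A1)] Suppose that only finitely many $\pi_t$ are non-zero, or that $X$ is finite-dimensional. Then $H^j(X,A;\calE)$ has a finite filtration whose quotients are subquotients of the groups $H^{j+t}(X,A;\pi_t)$. This is the twisted Atiyah--Hirzebruch spectral sequence.

\item[(A2)] Let $p\colon Y\to X$ be a fibre bundle whose fibre $Z$ is a closed manifold and whose structure group is a compact Lie group; finite coverings are included. Let $X$ be a space over $B$. Then $p^*\colon H^*(X;\calE)\to H^*(Y;\calE)$ is injective if $\chi(Z)=1$, or if $\chi(Z)\ne0$ and $\calE$ is rational.

Indeed, the Becker--Gottlieb transfer \cite{BG} is a fibrewise stable map $\calS\to\Sigma^\infty_XY_+$. Its composite with the projection to $\calS$ has degree $\chi(Z)$ on each fibre, so it acts invertibly on $H^*(X;\calE)$ in both cases.

\item[(A3)] If $\calE$ is rational, then it is a module over $H\bbQ$, so $H^*(X;\calE)$ is a module over $H^*(X;\bbQ)$. Let $Y\to X$ be a fibre bundle with compact fibre, where $X$ is a space over $B$. If classes $c_1,\dots,c_s\in H^*(Y;\bbQ)$ restrict to a basis of the cohomology of each fibre, then
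\[
H^*(Y;\calE)=c_1\cdot H^*(X;\calE)\oplus\dots\oplus c_s\cdot H^*(X;\calE),
\]
with each summand isomorphic to $H^*(X;\calE)$. This Leray--Hirsch theorem holds because the $c_i$ define a map of parametrized spectra over $X$ that is an equivalence on each fibre. For the same reason, an oriented vector bundle over $X$ has a Thom isomorphism and a Gysin sequence.

\item[(A4)] Parametrized spectra with fibre $C$ are classified by maps to $B\Aut(C)$, where $\Aut(C)$ is the monoid of self-equivalences of $C$. For $j\ge2$ we have $\pi_j(B\Aut(C))=[\Sigma^{j-1}C,C]$.
\end{itemize}

Finally, we state the theorem on sections in the metastable range.

\begin{theorem}[\cite{Lar}, {\cite[\S3]{KW}}]\label{thm:KW}
Let $E\to X$ be a fibration with $q$-connected fibres over a CW complex of dimension at most $2q+1$. Let $\calE$ be the fibrewise cofibre of $\Sigma^\infty_XE_+\to\calS$. Then $E\to X$ has a section if and only if the class of $\calS\to\calE$ in $H^0(X;\calE)$ is zero.
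\end{theorem}

\section{Flat Plane Bundles with Rational Holonomy}\label{app:flat}

The following well-known fact was used in \S\ref{subsec:group}. We include a proof for convenience.

\begin{lemma}\label{lem:rational}
There are a closed oriented surface $\Sigma$ of positive genus and a homomorphism $\pi_1(\Sigma)\to SL_2(\bbQ)$ whose associated real plane bundle has non-zero Euler class.
\end{lemma}

\begin{proof}
Lift the images of the standard generators of $\pi_1(\Sigma)$ to the universal cover of $SL_2(\bbR)$. The product of commutators in the surface relation then lies in $\pi_1(SL_2(\bbR))=\bbZ$. Milnor \cite{Mil1} showed that it equals the Euler number up to sign, and that it takes a value $\zeta\ne0$ for some representation in $SL_2(\bbR)$.

Replace the lifted generators of that representation by nearby elements lying over $SL_2(\bbQ)$. The product of commutators becomes $\zeta g^{-1}$, where $g$ lies over $SL_2(\bbQ)$ and is as close to the identity as we wish. We claim that $g$ is a product of four commutators of elements lying over $SL_2(\bbQ)$. Adding four handles to the surface then gives a rational representation with Euler number $\pm\zeta$.

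Write $U(t)$ and $L(t)$ for the upper and lower elementary matrices, and let $\Delta=\operatorname{diag}(2,1/2)$. A matrix in $SL_2$ with diagonal entries $\alpha,\alpha'$ and lower left entry $c\ne0$ equals
\[
U\big((\alpha-1)/c\big)\,L(c)\,U\big((\alpha'-1)/c\big).
\]
Choose a small rational $t$, and arrange that the entries of $g-1$ are at most $t^2$. Applying this formula to $gL(t)$ writes $g$ as a product of four rational elementary matrices with parameters $O(t)$. Each of them is a commutator, since $U(3t)=[\Delta,U(t)]$ and $L(3t)=[\Delta^{-1},L(t)]$. These identities lift to the universal cover by continuity in $t$, and the four factors stay close to the identity. This proves the claim.
\end{proof}

\end{document}
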